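\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\be}{\mathbf e}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}

\title{Bunched Center Bundles without Integral Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no finite amount of bunching forces the center bundle of a partially hyperbolic diffeomorphism to have integral manifolds. For every $r$ we construct a $C^1$-open set of ergodic volume preserving diffeomorphisms whose strong bundles dominate the $r$-th power of a two-dimensional center, and whose center has no complete integral surface. Almost every point lies on no integral surface at all. We also give a corank-1 example in dimension four, and examples whose center grows at an arbitrarily small exponential rate.
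\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $M$ be a closed Riemannian manifold and $\Delta\subset TM$ a continuous distribution. By an \emph{integral manifold} of $\Delta$ we mean a connected $C^1$ immersed manifold without boundary, however small, whose tangent space at each point is $\Delta$. It is \emph{complete} if the induced metric is complete, and $\Delta$ is \emph{weakly integrable} \cite{BBI} if every point lies on a complete integral manifold. These manifolds need not be unique and need not form a foliation.

Much of the interest in Frobenius theorems for continuous distributions comes from \emph{partially hyperbolic} diffeomorphisms. Such a map $f$ has a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles. Some iterate $f^n$ contracts $E^s$, expands $E^u$, and satisfies at every point
\begin{equation}\label{dom}
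\|Df^n|E^s\|<m(Df^n|E^c)^r,\qquad \|Df^n|E^c\|^r<m(Df^n|E^u)
\end{equation}
with $r=1$, where $m(A)=\|A^{-1}\|^{-1}$. We call $f$ \emph{$r$-dominated} if \eqref{dom} also holds with the exponent $r$, and we write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

The case $r=2$ is the dynamical form of involutivity. The strong components of the bracket of two center vector fields depend bilinearly on the two vectors, so invariance and \eqref{dom} force them to vanish. For $C^1$ bundles this gives integrability \cite[Theorem 4.1]{BW08}. In general the bundles are only H\"older continuous, and the problem has been to reach the same conclusion without differentiability. We prove that this is impossible for every value of $r$.

\subsection{Pinched center bundles}

Several inequalities go by the name of bunching. We use a two-sided condition which, for large $r$, implies any given one of them.

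\begin{defn}\label{pinched}
A partially hyperbolic diffeomorphism is \emph{$r$-pinched} if there are $n\ge1$ and a continuous function $\varphi>0$ such that all unit vectors $X^*\in E^*$ satisfy
\[
|Df^nX^s|<e^{-r\varphi},\qquad e^{-\varphi}<|Df^nX^c|<e^{\varphi},\qquad |Df^nX^u|>e^{r\varphi}.
\]
\end{defn}

This condition is $C^1$-open and independent of the metric. It implies $r$-domination and, for $r\geq2$, center bunching in the sense of \cite{BW10}.

\begin{thm}\label{main}
For every $r\ge1$ there is a non-empty $C^1$-open set $\mathcal U$ of volume preserving $C^2$ diffeomorphisms of $\T^{17}$, containing $C^\infty$ ones, such that every $f\in\mathcal U$ is ergodic and $r$-pinched, has $\dim E^c=2$, and satisfies:
\begin{enumerate}
\item[(i)] neither $E^c$ nor $E^{cs}$ has a complete integral manifold;
\item[(ii)] the union of all integral manifolds of $E^c$ and of $E^{cs}$ is meagre and has zero volume.
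\end{enumerate}
\end{thm}

The dimension of the center is optimal, since $E^c$, $E^{cs}$ and $E^{cu}$ are weakly integrable when $\dim E^c=1$ \cite{BBI}. We have not tried to minimize the dimension of the torus.

Rodriguez Hertz, Rodriguez Hertz and Ures, after recalling the bracket argument, asked whether bunching implies weak integrability \cite{HHUs}. If bunching is read as the near-conformality condition of \cite{BW10}, counterexamples come from automorphisms of nilmanifolds with non-involutive center \cite{Wil,BW08} and from their deformations \cite{Ham14}. These are not $2$-dominated. Under $2$-domination, integrability is known for Lipschitz bundles \cite{Par} and for corank-1 bundles with a continuous exterior derivative \cite{Tur}. The examples without center foliation in \cite{HHU,BGHP} have one-dimensional center, so they and their products are weakly integrable. To our knowledge, no $2$-dominated diffeomorphism was known whose center fails to be weakly integrable.

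\subsection{Corank one}

Without volume preservation, integrability already fails in the lowest dimension in which the center can have rank two.

\begin{thm}\label{four}
For every $r\ge1$ there is an $r$-dominated $C^\infty$ diffeomorphism $f_0$ of $\T^4$ with $\dim E^c=2$ such that every $f$ sufficiently $C^1$-close to $f_0$ satisfies \emph{(i)} and has a fixed point lying on no integral manifold of $E^c$ or $E^{cs}$.
\end{thm}

\begin{rem}
Luzzatto, T\"ureli and War \cite{LTW16,LTW19} proved that $\ker\omega$ has integral manifolds through every point if $\omega$ is a uniform limit of $C^1$ forms with $\|\omega_k\wedge d\omega_k\|e^{\|d\omega_k\|}\to0$. Theorem \ref{four} shows that the exponential factor cannot be dropped even for invariant bundles. Indeed, let $\omega_0$ be a smooth form which does not vanish on $E^u$, and let $\omega_k$ be $(f_0^k)^*\omega_0$ normalized to have length one. Then $\omega_k$ converges to a form defining $E^{cs}$, and
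\[
|\omega_k\wedge d\omega_k|\le C\,\|Df_0^k|E^{cs}\|^2/\|Df_0^k|E^u\|,
\]
which tends to zero exponentially when $r\ge2$.
\end{rem}

\subsection{Slow growth}

A principal application of the criterion in \cite{LTW16,LTW19} is that a dominated bundle along which $\|Df^n\|$ grows at most linearly is uniquely integrable. The next result shows that no exponential bound can replace linear growth, even for the existence of integral manifolds.

\begin{thm}\label{slow}
For every $\chi\in(0,1)$ there are a volume preserving partially hyperbolic $C^\infty$ diffeomorphism $g$ with $\dim E^c=3$ and a constant $C$ such that
\[
\|Dg^{\pm n}|E^c\|\le Ce^{\chi n},\qquad \|Dg^n|E^s\|\le Ce^{-n},\qquad \|Dg^{-n}|E^u\|\le Ce^{-n}
\]
at every point and for all $n\ge0$, and such that \emph{(i)} and \emph{(ii)} hold.
\end{thm}

Our construction uses exponential growth in the center, and it leaves the following case open.

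\begin{Question}
Is $E^c$ weakly integrable if $\|Df^{\pm n}|E^c\|$ grows subexponentially?
\end{Question}

\section{Strategy and main technical steps}\label{strategy}

We first build a dissipative skew product whose center surfaces are graphs of a continuous function. These graphs have cuspidal edges which meet in pairs at swallowtail points. No $C^1$ integral surface passes through a swallowtail point, and a complete one would have to reach such a point. We then add the recurrence needed to preserve a volume, keeping the center close enough to the original one for the obstruction to survive.

Fix $r\geq 1$. Let $B$ be a two-dimensional torus and $Q=B\times\T^d$, with $d=2$ or $3$. All tori carry flat metrics.

\begin{prop}\label{model}
There is an $r$-dominated $C^\infty$ diffeomorphism of $Q$ of the form
\begin{equation}\label{f0}
f_0(b,p)=(\psi(b),\,Lp+v(b)\be),
\end{equation}
where $\be$ is an eigenvector of $L\in SL(d,\Z)$, with the following properties. Its bundles $E_0^*$ do not depend on $p$, the bundle $E_0^{cu}$ is constant, and $\dim E^c_0=2$. The map $\psi$ has a hyperbolic source $c$, and $P=(c,0)$ is a fixed point of $f_0$ at which $\|Df_0^{-1}|E_0^c\|<1$. If $d=3$ then $f_0$ is $2r$-pinched.
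\end{prop}

The form \eqref{f0}, and the use of a cohomological equation to describe its center, come from \cite{HHU}, where the base is a circle. Hammerlindl \cite{Ham16} used higher-dimensional bases to produce center-stable tori.

For $*=s,u,cs,cu$, let $\cC^*_\eta$ be the closed cone of vectors at angle at most $\eta$ from $E_0^*$. An \emph{$\eta$-surface} is a $C^1$ immersed surface tangent to $\cC^c_\eta:=\cC^{cs}_\eta\cap\cC^{cu}_\eta$. The \emph{radius} of an immersed manifold $\Sigma$ at a point is the infimum of the lengths of the paths in $\Sigma$ which start there and are contained in no compact subset of $\Sigma$. A complete manifold has infinite radius.

\begin{prop}\label{nonint}
For every $\delta>0$ and all sufficiently small $\eta>0$, there is no complete $\eta$-surface, and no $\eta$-surface has radius at least $\delta$ at a point $(b,p)$ with $|b-c|<\eta$.
\end{prop}

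Call a diffeomorphism $h$ of $Q$ \emph{admissible} if at every point
\[
Dh(E_0^u)\cap E_0^{cs}=0\qquad\text{and}\qquad Dh(E_0^{cu})\cap E_0^s=0.
\]
This $C^1$-open condition is the $h$-transversality of \cite{BGHP}. As shown there, it makes $f_0^Nhf_0^N$ partially hyperbolic for large $N$.

Given a smooth family $(g_a)_{a\in\T^6}$ of diffeomorphisms of $Q$, call a measure on $Q\times\T^6$ \emph{balanced} if it has the same image under $(q,a)\mapsto q$ and $(q,a)\mapsto g_a(q)$. A \emph{volume} is a probability measure with smooth positive density.

\begin{prop}\label{pert}
Let $d=3$. There is a smooth family $(h_a)_{a\in\T^6}$ of admissible diffeomorphisms, with $h_0=\id$, such that for every $N\ge1$ the family $g_a=f_0^Nh_af_0^N$ has balanced volumes giving mass arbitrarily close to $1$ to any prescribed neighbourhood of $(P,0)$.
\end{prop}

The last step realizes a balanced family as the middle bundle of a single conservative map.

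\begin{prop}\label{volume}
Let $\nu$ be a balanced volume for a smooth family $(g_a)$. There is a volume $\vol$ on $M=Q\times\T^6\times\T^6$, with marginal $\nu$ on the first two factors, which is preserved by smooth diffeomorphisms $f_k$, $k\geq1$, of the form
\[
f_k(q,a,\bar a)=(g_a(q),\,\ast\,,\,a).
\]
For large $k$ there is a continuous $Df_k$-invariant splitting $G^0\oplus G^+\oplus G^-$. As $k\to\infty$ it converges uniformly to the splitting given by the three factors, and $\|Df_k^{-1}|G^+\|$ and $\|Df_k|G^-\|$ tend uniformly to zero.
\end{prop}

Coupling with a strongly hyperbolic map was used by Berger and Carrasco \cite{BC} for area preserving center maps. Here the maps $g_a$ are dissipative, and the strong directions absorb their Jacobians.

To prove Theorem \ref{main} we choose $\nu$ concentrated near $(P,0)$. A typical orbit then spends most of its time where the center is expanded. An integral surface through such an orbit would grow until it contradicts Proposition \ref{nonint}.

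Proposition \ref{model} is proved in Sections \ref{sec:flow}--\ref{sec:dom}, and Propositions \ref{nonint}, \ref{pert} and \ref{volume} in Sections \ref{sec:nonint}, \ref{sec:pert} and \ref{sec:vol}. The theorems are deduced in Sections \ref{sec:rec}--\ref{sec:app}.

\section{The base flow}\label{sec:flow}

If $d=2$, let $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda_s<1<\lambda$. If $d=3$, let $L$ be the companion matrix of $t(t-2)(t-j)-1$ for an integer $j\ge2^{5r}$. This polynomial is negative at $0,2,j$ and positive at $1$, so the eigenvalues satisfy
\[
0<\lambda_s<1<\lambda<2,\qquad \lambda_u>\lambda^{5r},\qquad \lambda_s\lambda\lambda_u=1.
\]
Let $\be_s,\be,\be_u$ be corresponding unit eigenvectors, with $\be_u$ omitted if $d=2$. Put
\[
\ell=\log\lambda,\qquad \epsilon=\ell/(5r),\qquad \kappa=5r\ell,
\]
and $S(z)=\sin z\cos z\,(\kappa\cos^2z+\epsilon\sin^2z)$. On $B=(\R/2\pi\Z)^2$, let $\psi$ be the time-one map of the flow
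\begin{equation}\label{flow}
\begin{aligned}
\dot y&=-\epsilon\sin y\cos y,\\
\dot z&=S(z)\sin^2y+S(z-\tfrac\pi2)\cos^2y-\sin2y\,\sin z .
\end{aligned}
\end{equation}
The flow commutes with the group of order eight generated by
\[
\iota_1(y,z)=(y+\pi,z),\qquad \iota_2(y,z)=(-y,z+\pi),\qquad \iota_3(y,z)=(y,-z).
\]
It has four equilibria of each of the following types.
\[
\begin{array}{l|c|c}
&(y,z)\bmod\pi&\text{eigenvalues}\\ \hline
\text{sources}&(\pi/2,0)&\epsilon,\ \kappa\\
\text{fast saddles}&(0,\pi/2)&-\epsilon,\ \kappa\\
\text{slow saddles}&(\pi/2,\pi/2)&\epsilon,\ -\epsilon\\
\text{sinks}&(0,0)&-\epsilon,\ -\epsilon
\end{array}
\]
We call the first two types \emph{fast} and the last two \emph{slow}. The group generated by $\iota_1,\iota_2$ is transitive on the sources and on the sinks. We single out the source $c=(\pi/2,0)$ and the sink $o=(0,0)$.

Let $K$ be the union of the stable manifolds of the fast equilibria, and $\Lambda$ the union of the unstable manifolds of the slow ones.

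\begin{lem}\label{base}
The set $\Lambda$ is an attractor with dual repeller $K$. It consists of a closed curve $\Lambda_+$ through $o$ and $(\pi,\pi)$ and a disjoint closed curve $\Lambda_-$ through $(\pi,0)$ and $(0,\pi)$. Their basins $\Omega_\pm$ are open and connected, and:
\begin{enumerate}
\item[(a)] the circle $y=\pm\pi/2$ lies in $\Omega_\pm$, apart from its two sources, and every other circle $y=\mathrm{const}$ meets both $\Omega_+$ and $\Omega_-$;
\item[(b)] $\big([0,\frac\pi2]\times(-\frac\pi2,\frac\pi2)\big)\setminus\{c\}\subset\Omega_+$ and $(\frac\pi2,\pi]\times\{0\}\subset\Omega_-$.
\end{enumerate}
\end{lem}

\begin{proof}
Every limit set is a chain transitive subset of one of the circles $y\in\frac\pi2\Z$. On each of these the flow has two attracting and two repelling points, so every limit set is an equilibrium.

The rectangle $\mathcal R=(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$ is forward invariant, since $\dot z=\mp\sin 2y$ at $z=\pm\frac\pi2$. Near the corner $(0,\frac\pi2)$ we have
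\[
\dot z=(\kappa+o(1))(z-\tfrac\pi2)-\sin2y\,\sin z,
\]
which is negative in $\mathcal R$. Hence no orbit in $\mathcal R$ converges to this corner or, by symmetry, to $(0,-\frac\pi2)$. All orbits in $\mathcal R$ therefore converge to $o$.

The unstable direction at $(\frac\pi2,\frac\pi2)$ is spanned by $(\epsilon,1)$, so the left unstable separatrix enters $\mathcal R$ and ends at $o$. The symmetries permute the eight unstable separatrices of the slow saddles transitively. It follows that both slow saddles on $y=\frac\pi2$ are joined to $o$ and to $(\pi,\pi)$. This gives $\Lambda_+$, and $\Lambda_-=\iota_1\Lambda_+=\iota_2\Lambda_+$.

The unstable separatrices of the fast saddles lie in the circles $y\in\pi\Z$ and also end at sinks. Thus the flow is Morse--Smale, and the closed union of unstable manifolds $\Lambda$ is an attractor with dual repeller $K$. Statements (a) and (b) follow from the behaviour in $\mathcal R$ and on the invariant circles $y\in\frac\pi2\Z$ and $z\in\pi\Z$.
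\end{proof}

The only ergodic measures of $\psi$ are the Dirac masses at the equilibria. The semi-uniform subadditive ergodic theorem \cite{SS} therefore gives the following statement, and the same one for $\psi^{-1}$.

\begin{enumerate}
\item[(U)] Let $B'\subset B$ be compact with $\psi(B')\subset B'$, and let $(\alpha_n)$ be a subadditive sequence of continuous functions on $B'$. If $\lim\alpha_n/n<0$ at every equilibrium in $B'$, then $e^{\alpha_n}\to0$ exponentially and uniformly on $B'$.
\end{enumerate}

The forward orbit of a compact subset of $B\setminus K$ lies in such a set $B'$ containing only slow equilibria. Likewise, the backward orbit of a compact subset of $B\setminus\Lambda$ lies in one containing only fast equilibria.

\section{Domination}\label{sec:dom}

In this section we choose $v$ and prove Proposition \ref{model}. Write $\psi(y,z)=(\phi(y),\psi_2(y,z))$, and set $\mu=\partial_z\psi_2>0$ and $\mu_n=\prod_{0\le i<n}\mu\circ\psi^i$.

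\begin{lem}\label{choice}
There is a smooth function $v$ on $B$, with $v(y,0)=0$ and $v\circ\iota_1=v\circ\iota_2=-v$, such that
\begin{equation}\label{w}
w:=\partial_zv+\lambda\sin y-\mu\sin\phi(y)
\end{equation}
is positive on $\Omega_+$ and negative on $\Omega_-$.
\end{lem}

\begin{proof}
Take smooth functions $w_\pm\ge0$ which are positive exactly on $\Omega_\pm$, and let $\bar w_\pm(y)$ be their averages in $z$. Near any $y$, the equation
\[
k_+\bar w_+-k_-\bar w_-=\lambda\sin y-\sin\phi(y)
\]
has positive smooth solutions $k_\pm(y)$. Indeed, by Lemma \ref{base}(a) both averages are positive unless $y=\pm\pi/2$, and there $\bar w_\pm>0$ and the right side is $\pm(\lambda-1)$. A partition of unity gives global positive solutions.

The function $w=k_+w_+-k_-w_-$ has the required signs and has average $\lambda\sin y-\sin\phi(y)$ in $z$. Averaging with signs over the symmetry group keeps both properties and gives $w\circ\iota_1=w\circ\iota_2=-w$ and $w\circ\iota_3=w$.

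Since $\mu$ is even in $z$ with average $1$, the function $w-\lambda\sin y+\mu\sin\phi(y)$ is even in $z$ with average $0$. Its primitive $v$ from $z=0$ is therefore well defined on $B$, vanishes at $z=0$ and $z=\pi$, and has the stated symmetries.
\end{proof}

Along $TB\oplus\R\be$, the derivative of \eqref{f0} is that of the map
\[
\hat f(b,x)=(\psi(b),\lambda x+v(b))
\]
of $B\times\R$. This derivative does not depend on $x$, so it is a cocycle over $\psi$. The maps $(b,x)\mapsto(\iota_ib,-x)$, $i=1,2$, commute with $\hat f$, and the maps $(b,p)\mapsto(\iota_ib,-p)$ commute with $f_0$.

The plane field $\ker dy$ is invariant. On it we use the linear coordinates $dz$ and $\theta=dx-\sin y\,dz$. By \eqref{w}, the matrix of $D\hat f$ in these coordinates is
\begin{equation}\label{matrix}
\begin{pmatrix}\mu&0\\ w&\lambda\end{pmatrix}.
\end{equation}

\begin{lem}\label{split}
There is a continuous invariant splitting $TB\oplus\R=E\oplus F$, where $F\subset\ker dy$ is a $C^1$ line field. The Lyapunov exponents at the equilibria are
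\[
\begin{array}{l|c|c}
&E&F\\ \hline
\text{fast}&\pm\epsilon,\ \ell&\kappa\\
\text{slow}&\pm\epsilon,\ -\epsilon&\ell
\end{array}
\]
and $E(c)=\ker dz$.
\end{lem}

\begin{proof}
On $B\setminus\Lambda$ define
\begin{equation}\label{s}
s=\sum_{n\ge1}\lambda^{n-1}\,\frac{w}{\mu_n}\circ\psi^{-n}.
\end{equation}
The series converges locally uniformly by (U), since $\kappa>\ell$. It satisfies $\mu\cdot s\circ\psi=w+\lambda s$, so the line $F=\{\theta=s\,dz\}$ is invariant under \eqref{matrix}. On $\Lambda$ put $F=\R\partial_x$, which is also invariant.

Let $b_0\in\Lambda_\pm$. Its backward orbit converges to a slow equilibrium, where $\pm w>0$ and $\mu=e^{-\epsilon}$. So the $n$-th term of \eqref{s} at $b_0$ tends to $\pm\infty$. Each term is continuous, and on $\Omega_\pm$ all terms have the same sign. Hence $s(b)\to\pm\infty$ as $b\to b_0$, and $F$ is continuous on $B$.

The exponents on $F$ and on the quotient by $F$ are those in the table. By (U), $F$ dominates the quotient uniformly, so the graph transform gives a continuous invariant complement $E$.

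The quantity $\|D\hat f^n|E\|\,\|D\hat f^n|F\|^{-1}\|(D\psi^n)^{-1}\|$ has exponent at most $\ell-\kappa+\epsilon<0$ at fast equilibria and at most $2\epsilon-\ell<0$ at slow ones. By (U) it tends to zero uniformly. This is the hypothesis of the $C^1$ section theorem \cite[\S3]{HPS} for the graph transform on lines near $F$, so $F$ is $C^1$.

Finally, the circle $z=0$ is invariant and $v$ vanishes on it. So $\partial_y$ and $\partial_x$ are eigenvectors at $c$ with exponents $\epsilon$ and $\ell$, and they span $E(c)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Identify $\partial_x$ with $\be$ and set
\[
E_0^s=\R\be_s,\qquad E^c_0=E,\qquad E_0^u=F\oplus\R\be_u.
\]
The bundle $E_0^{cu}=TB\oplus\R\be\oplus\R\be_u$ is constant. Since $\log\lambda_s\le-\ell$, the table and (U) show that $f_0$ is partially hyperbolic and $r$-dominated. At $P$, the restriction of $Df_0$ to $E^c_0$ is $\operatorname{diag}(e^\epsilon,\lambda)$ in an orthonormal basis.

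If $d=3$, choose a continuous $\varphi_0>0$ on $B$ equal to $2\ell$ at fast equilibria and to $2\epsilon$ at slow ones. At each equilibrium the center exponents have modulus less than $\varphi_0$ and the others have modulus greater than $2r\varphi_0$. By (U), $f_0$ is $2r$-pinched with $\varphi=\sum_{0\le i<n}\varphi_0\circ\psi^i$ for large $n$.
\end{proof}

We next describe $E$ away from $K$. The function $u=\sum_{n\ge0}\lambda^{-n-1}v\circ\psi^n$ is continuous on all of $B$ and vanishes on $z=0$. The function
\[
\xi(b,x)=x+u(b)
\]
satisfies $\xi\circ\hat f=\lambda\xi$. Let $Y$ be the unit vector field spanning $F$ which has $dz(Y)>0$ off $\Lambda$ and equals $\pm\partial_x$ on $\Lambda_\pm$. It is continuous by the proof of Lemma \ref{split}, and hence $C^1$.

\begin{lem}\label{xi}
On $\Omega_\pm$ the function $u$ is $C^1$, and
\[
E=\ker d\xi,\qquad \pm(\partial_zu+\sin y)>0,\qquad \pm d\xi(Y)>0.
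\]
\end{lem}

\begin{proof}
By (U), $\|D\psi^n\|$ and $\|D\hat f^n|E\|$ are $O(e^{2\epsilon n})$ locally uniformly on $\Omega_\pm$. Since $2\epsilon<\ell$, the series for $u$ can be differentiated term by term. For $X\in E$ we have $d\xi(X)=\lambda^{-n}d\xi(D\hat f^nX)\to0$, so $E=\ker d\xi$.

On $\ker dy$ we have $d\xi=\theta+\sigma\,dz$, where $\sigma=\partial_zu+\sin y$. From $\xi\circ\hat f=\lambda\xi$ and \eqref{matrix} we get $\lambda\sigma=w+\mu\cdot\sigma\circ\psi$. Iterating gives
\[
\sigma=\sum_{n\ge0}\lambda^{-n-1}\mu_n\cdot w\circ\psi^n,
\]
so $\pm\sigma>0$. Off $\Lambda$, the number $d\xi(Y)$ is a positive multiple of $s+\sigma$, and on $\Lambda_\pm$ it equals $\pm1$.
\end{proof}

\section{Non-integrability}\label{sec:nonint}

The following lemma is the obstruction behind all three theorems.

\begin{lem}\label{tip}
No integral surface of $E_0^c$ passes through a point over a source.
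\end{lem}

\begin{proof}
Such a surface is tangent to $TB\oplus\R\be$, so locally it is an integral surface of $E$ in $B\times\R$. By symmetry and translation in $x$, we may assume that it passes through $(c,0)$. Since $E(c)=\ker dz$, it contains a $C^1$ graph $z=Z(x,y)$ over a small open square centered at $(0,\frac\pi2)$, with $Z(0,\frac\pi2)=0$, $|Z|<\frac\pi2$ and $|\partial_xZ|<1$.

At a point of the graph over $\Omega_\pm$, Lemma \ref{xi} gives $1+\partial_zu\,\partial_xZ=0$. Thus $|\partial_zu|>1$, and $\partial_zu$ has the sign of $\partial_zu+\sin y$. Therefore
\begin{equation}\label{signs}
\partial_xZ<0\ \text{ over }\Omega_+,\qquad \partial_xZ>0\ \text{ over }\Omega_-.
\end{equation}

The half $y<\frac\pi2$ of the graph lies over $\Omega_+$ by Lemma \ref{base}(b), so $\xi$ is constant on it. By the continuity of $u$,
\[
x+u\big(\tfrac\pi2,Z(x,\tfrac\pi2)\big)=0.
\]
Since $u(c)=0$, we have $Z(x,\frac\pi2)\ne0$ for $x\ne0$. These points of the graph then lie over $\Omega_+$, and $Z(\cdot,\frac\pi2)$ is strictly decreasing by \eqref{signs}.

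Fix a small $x_0>0$. For $y$ slightly larger than $\frac\pi2$ we still have $Z(-x_0,y)>0>Z(x_0,y)$. At the first zero of $Z(\cdot,y)$ in $[-x_0,x_0]$ we have $\partial_xZ\le0$. But this point lies over $(y,0)\in\Omega_-$, which contradicts \eqref{signs}.
\end{proof}

To pass to $\eta$-surfaces we use a standard limit argument; compare \cite{BBI,Ham14}.

\begin{lem}\label{limit}
Let $\Delta$ be a continuous distribution on a closed manifold. Let $\Sigma_j$ be $C^1$ immersed manifolds of dimension $\operatorname{rank}\Delta$ whose angle with $\Delta$ tends uniformly to zero. Suppose that their radii at points $q_j\to q$ are bounded away from zero. Then $\Delta$ has an integral manifold through $q$ consisting of accumulation points of the sequence $(\Sigma_j)$.
\end{lem}

\begin{proof}
In a small chart around $q$, and for large $j$, the tangent spaces of $\Sigma_j$ are graphs of slope at most $1$ over $\Delta(q)$. By the bound on the radii, radial segments in $\Delta(q)$ of a fixed small length lift to paths in $\Sigma_j$ starting at $q_j$. Hence $\Sigma_j$ contains a $1$-Lipschitz graph through $q_j$ over a fixed ball. A subsequence of these graphs converges uniformly. Their derivatives converge uniformly as well, by the continuity of $\Delta$, and the limit is tangent to $\Delta$.
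\end{proof}

\begin{proof}[Proof of Proposition \ref{nonint}]
The statement about radii follows from Lemmas \ref{tip} and \ref{limit}.

Suppose that there are complete $\eta_j$-surfaces with $\eta_j\to0$. Their set $J$ of accumulation points is compact and non-empty. By Lemma \ref{limit}, each point of $J$ lies on an integral surface of $E_0^c$ contained in $J$. The projection $J'\subset B$ of $J$ is thus a compact set which contains no source.

Over $\Omega_\pm$ the bundle $E=\ker d\xi$ projects isomorphically to $TB$. Hence $J'\cap\Omega_\pm$ is open and closed in $\Omega_\pm$. It is empty, because $\Omega_\pm$ is connected and has $c$ in its closure.

The form $dy$ is non-zero on $E$, because it vanishes on $F$. So $y(J')$ is open and closed in the circle, and $J'$ meets $y=\frac\pi2$. By Lemma \ref{base}(a) this circle consists of sources and points of $\Omega_+$, a contradiction.
\end{proof}

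The next lemma transfers non-integrability from $E^c$ to $E^{cs}$.

\begin{lem}\label{cs}
Let $f$ be a partially hyperbolic diffeomorphism of a torus such that $E^s$ is complementary to a constant distribution. If $E^{cs}$ has an integral manifold through a point, then so does $E^c$. If $E^{cs}$ has a complete integral manifold, then there are complete surfaces whose angle with $E^c$ is uniformly as small as we wish.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the linear foliation tangent to the constant distribution. The leaves of $f^j(\mathcal G)$ are complete and their tangent spaces converge uniformly to $E^{cu}$. By Lemma \ref{limit}, $E^{cu}$ has an integral manifold through every point. Intersecting it transversally with one of $E^{cs}$ gives the first claim. For the second, take the leaves of the foliation induced by $f^j(\mathcal G)$, with $j$ large, on the complete integral manifold of $E^{cs}$.
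\end{proof}

\section{The perturbation}\label{sec:pert}

In this section $d=3$ and we prove Proposition \ref{pert}. We need admissible maps which send points from the sinks back to the sources. A map which preserves $F$, or which preserves $E$, keeps $F$ transverse to $E$. We construct one which at each point does one or the other.

\begin{lem}\label{finger}
There is a smooth isotopy $(H_t)_{t\in[0,1]}$ of admissible diffeomorphisms with $H_0=\id$ and $H_1(o,0)=(c,0)$.
\end{lem}

\begin{proof}
We first work in $B\times\R$. Let $\Gamma$ be the segment $\{0\le y\le\frac\pi2,\ z=x=0\}$ from $(o,0)$ to $(c,0)$. We have $\xi=0$ on $\Gamma$. Since $dy(Y)=0$, there is a thin open disc $D\supset\Gamma$ transverse to $Y$. For small $\tau$, the flow $Y^t$ of $Y$ embeds $D\times[-\tau,\tau]$ as a flow box.

By Lemma \ref{base}(b), and since $dz(Y)>0$ at $c$, the orbit segments through $\Gamma$ lie over $\Omega_+$ except at the single point $(c,0)$. By Lemma \ref{xi}, $\xi$ is strictly increasing along each of them. We can therefore choose $\alpha>0$ and then shrink $D$ around $\Gamma$ so that:
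\begin{itemize}
\item $|\xi|<\alpha/2$ on $D$, and $\pm\xi>4\alpha$ on $Y^{\pm\tau}(D)$;
\item every point of the flow box with $|\xi|\ge\alpha$ lies over $\Omega_+$.
\end{itemize}
In particular $d\xi(Y)>0$ wherever $|\xi|\ge\alpha$. So for $\alpha\le|l|\le4\alpha$, the orbit segment of $\zeta\in D$ meets $\{\xi=l\}$ at exactly one time $T(\zeta,l)$. The function $T$ is $C^1$, satisfies $\partial_lT>0$, has the sign of $l$, and is bounded away from zero.

Let $\beta(l)$ be smooth, non-decreasing in $|l|$, equal to $0$ near $[-\alpha,\alpha]$ and equal to $1$ for $|l|\ge2\alpha$. For small $\epsilon_1>0$, the function $\widetilde T=\beta T+(1-\beta)\epsilon_1l$ satisfies
\[
\partial_l\widetilde T=\beta\,\partial_lT+(1-\beta)\epsilon_1+\beta'\,(T-\epsilon_1l)>0.
\]
Thus $(\zeta,l)\mapsto Y^{\widetilde T(\zeta,l)}(\zeta)$ is a $C^1$ chart defined on $D\times(-4\alpha,4\alpha)$. In this chart $F$ is spanned by $\partial_l$, the disc $D$ is $\{l=0\}$, and $E=\ker dl$ wherever $|l|>2\alpha$.

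Let $\Phi_t$ be a smooth compactly supported flow on $D$ with $\Phi_1(o,0)=(c,0)$. Let $\beta_1(l)$ be a cutoff function equal to $1$ on $[-3\alpha,3\alpha]$ with support in $(-4\alpha,4\alpha)$. Define
\[
\hat H_t(\zeta,l)=(\Phi_{t\beta_1(l)}(\zeta),\,l),
\]
and extend it by the identity. It preserves $F$ where $|l|<3\alpha$ and preserves $E$ where $|l|>2\alpha$. Hence $D\hat H_t(F)\cap E=0$ everywhere.

The support of $\hat H_t$ can be taken as close to $\{x=0\}$ as we wish. Write points near $0\in\T^3$ as $p=x\be+p'$ with $p'\in\R\be_s\oplus\R\be_u$. Take a cutoff function $\beta_2$ with small support and $\beta_2(0)=1$, and set
\[
H_t(b,x,p')=\big(\hat H_{t\beta_2(p')}(b,x),\,p'\big).
\]
The derivative of $H_t$ preserves $E\oplus F$ and is the identity on the quotient. Therefore it preserves $E_0^{cu}$. A vector of $E_0^u$ which it maps into $E_0^{cs}$ has no $\be_u$ component, so it lies in $F$ and is mapped into $E$. Such a vector is zero. Thus $H_t$ is a $C^1$ isotopy of admissible maps.

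Since admissibility is open, we may approximate it by a smooth isotopy starting at the identity. Composing with small translations restores $H_1(o,0)=(c,0)$.
\end{proof}

Conjugating by the symmetries gives four such isotopies, which pair the four sinks with the four sources. Running through each of them forwards and backwards, we obtain a smooth loop $(\mathcal H_t)_{t\in\R/\Z}$ of admissible maps with $\mathcal H_0=\id$. For $a\in\T^6=\R^6/\Z^6$, let $h_a$ be $\mathcal H_{a_6}$ followed by the translation
\[
(y,z,p)\mapsto\big(y+\epsilon_0\sin2\pi a_1,\ z+\epsilon_0\sin2\pi a_2,\ p+(a_3,a_4,a_5)\big).
\]
Translations in $p$ preserve the bundles, so every $h_a$ is admissible if $\epsilon_0>0$ is small.

Fix $N\geq1$ and let $g_a=f_0^Nh_af_0^N$. Call $a$ \emph{regular} if $\cos2\pi a_1\cos2\pi a_2\neq0$. For every $q$, the map $a\mapsto g_a(q)$ is a submersion at regular parameters.

\begin{lem}\label{trans}
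There is $j\ge1$ such that any point of $Q$ is sent to any point of $Q$ by a composition of exactly $j$ maps $g_a$ with regular parameters.
\end{lem}

\begin{proof}
We may replace $g_a$ by the conjugate maps $h_af_0^{2N}$. With $a_6=0$ we can follow any $\epsilon_0/2$-pseudo-orbit of $\psi^{2N}$ in the base, and choose the fiber coordinate freely at each step. Such pseudo-orbits lead from any point of $B$ to some sink, and from some source to any point of $B$.

The point $(o,0)$ is fixed by $f_0$, and a suitable value of $a_6$ sends it to $(c,0)$. From $c$, pseudo-orbits lead along $z=0$ to $o$ and to $(\pi,0)$, and through a slow saddle to $(\pi,\pi)$. Applying $\iota_1$, we can also pass from $(\pi,0)$ to $(0,\pi)$. By symmetry we can pass from each sink to every sink, and hence to every source. So any two points of $Q$ are joined by some composition.

The set of points which can be sent to $P$ in exactly $i$ steps is open, by the submersion property. So is the set of points to which $P$ can be sent in exactly $i$ steps. Both sets increase with $i$, because $0$ is regular and $g_0(P)=P$. By compactness both equal $Q$ for some $i$, and we take $j=2i$.
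\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
For $(q_0,a^1,\dots,a^j)\in Q\times(\T^6)^j$, put $q_i=g_{a^i}(q_{i-1})$. By Lemma \ref{trans}, every point of $Q\times Q$ is the value of $(q_0,q_j)$ at a point where this map is a submersion. A partition of unity then shows that every measure with smooth density on $Q\times Q$ is the image of a measure with smooth non-negative density.

Let $\varpi_0$ be normalized Lebesgue measure on $Q\times(\T^6)^j$, and let $\rho_0,\rho_j$ be its images under $q_0,q_j$. Both are smooth. Lift $\rho_j\times\rho_0$ to a smooth probability measure $\varpi_1$. Under the volume $(\varpi_0+\varpi_1)/2$, the variables $q_0$ and $q_j$ have the same law. Let $\nu_1$ be the average over $0\le i<j$ of the laws of $(q_i,a^{i+1})$. These maps are surjective submersions, so $\nu_1$ is a volume. It is balanced, because the difference of its two images telescopes to zero.

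The map $(q,a)\mapsto(q,g_a(q))$ is a submersion at $(P,0)$, with value $(P,P)$. Let $\rho'$ be a smooth probability measure supported very near $P$. Then $\rho'\times\rho'$ lifts to a smooth balanced probability measure $\nu_2$ supported in the prescribed neighbourhood of $(P,0)$. The volumes $t\nu_1+(1-t)\nu_2$, with $t>0$ small, are as required.
\end{proof}

\section{Volume preservation}\label{sec:vol}

In this section we prove Proposition \ref{volume}. Let $\bar\nu$ be the image of $\nu$ under the diffeomorphism $(q,a)\mapsto(g_a(q),a)$. Since $\nu$ is balanced, $\nu$ and $\bar\nu$ have the same marginal $\rho$ on $Q$. Write
\[
\nu=\rho(dq)\,\nu_q(da),\qquad \bar\nu=\rho(dq)\,\bar\nu_q(d\bar a),\qquad \vol=\rho(dq)\,\nu_q(da)\,\bar\nu_q(d\bar a).
\]
Moser's construction \cite{Mos} gives diffeomorphisms $A_q,\bar A_q$ of $\T^6$ which send $\nu_q,\bar\nu_q$ to Lebesgue measure. They depend smoothly on $q$: for a density $\varrho$, one integrates the vector field $\nabla\Delta^{-1}(\varrho-1)/((1-t)\varrho+t)$ over $0\le t\le1$, where $\Delta$ is here the Laplacian.

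For an integer $k\ge1$, define $f_k(q,a,\bar a)=(q',a',\bar a')$ by
\begin{equation}\label{fk}
q'=g_a(q),\qquad \bar a'=a,\qquad A_{q'}(a')+\bar A_q(\bar a)=ka.
\end{equation}
These equations also determine $(q,a,\bar a)$ smoothly from $(q',a',\bar a')$, so $f_k$ is a diffeomorphism.

Under $\vol$, the pair $(q,a)$ has law $\nu$, and $\bar A_q(\bar a)$ is uniform and independent of it. Hence $(q',\bar a')$ has law $\bar\nu$, and $A_{q'}(a')=ka-\bar A_q(\bar a)$ is uniform and independent of $(q',\bar a')$. This says that $(q',a',\bar a')$ has law $\vol$.

Let $X=(X_q,X_a,X_{\bar a})$ be a tangent vector and $X'=Df_kX$. Differentiating \eqref{fk} gives
\[
|X'_q|+|X'_{\bar a}|\le C|X|,\qquad |X'_a|\ge C^{-1}k|X_a|-C|X|,
\]
with $C$ independent of $k$. For large $k$, the cone $\{|X_a|\ge k^{-1/2}|X|\}$ is therefore expanded by at least $k^{1/2}/(2C)$, and it is mapped to within an angle $O(k^{-1/2})$ of the second factor. By the cone criterion there is a continuous invariant splitting $G^+\oplus G'$, where $G^+$ has rank six and lies in the image of the cone, and $G'$ meets the cone only at zero.

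The same argument applies to $f_k^{-1}$ with $a$ and $\bar a$ exchanged, and gives a splitting $G^-\oplus G''$. The bundle $G^0=G'\cap G''$ has rank $\dim Q$, and its vectors satisfy $|X_a|,|X_{\bar a}|\le k^{-1/2}|X|$. This proves the proposition. \qed

\section{Recurrence}\label{sec:rec}

We now prove Theorem \ref{main}. Take $d=3$, so that $M=Q\times\T^6\times\T^6$ has dimension $17$. Let $(h_a)$ be given by Proposition \ref{pert}.

Choose $\delta>0$ so that the closed ball $V$ of radius $2\delta$ about $c$ lies in the unstable manifold of $c$. Choose $\eta<\delta$ so that Proposition \ref{nonint} holds with $\delta/4$ in place of $\delta$, and so that $\cC^u_\eta\cap\cC_\eta^{cs}=\cC_\eta^s\cap\cC_\eta^{cu}=0$.

\begin{lem}\label{cones}
There are $N\ge1$, $\epsilon_2>0$ and a continuous function $\varphi>0$ on $Q\times\T^6$ such that the derivative $\mathcal D=D_qg_a$ of $g_a=f_0^Nh_af_0^N$ has the following properties for all $(q,a)$.
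\begin{enumerate}
\item[(a)] $\mathcal D$ maps $\cC_\eta^u$ and $\cC_\eta^{cu}$ strictly into themselves, and $\mathcal D^{-1}$ does the same for $\cC_\eta^s$ and $\cC_\eta^{cs}$.
\item[(b)] For unit vectors $X$ in the indicated cones,
\begin{align*}
|\mathcal DX|&>e^{r\varphi}\ \text{ on }\cC_\eta^u, & |\mathcal DX|&>e^{-\varphi}\ \text{ on }\cC_\eta^{cu},\\
|\mathcal D^{-1}X|&>e^{r\varphi}\ \text{ on }\cC_\eta^s, & |\mathcal D^{-1}X|&>e^{-\varphi}\ \text{ on }\cC_\eta^{cs}.
\end{align*}
\item[(c)] If $|a|\le2\epsilon_2$ and $g_a(q)$ lies over $V$, then $|\mathcal DX|>3$ for unit $X\in\cC_\eta^{cu}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be a large multiple of the integer $n$ for which $f_0$ is $2r$-pinched. Then $f_0^N$ satisfies the inequalities of Definition \ref{pinched}, with exponent $2r$, for a Birkhoff sum $S_N$ which tends to infinity uniformly. Put $\Theta=S_N(q)+S_N(h_af_0^Nq)$.

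A unit vector in $\cC^u_\eta$ has $E^u_0$-component bounded below. Its image under $Df_0^N$ makes an angle $o(1)$ with $E_0^u$. By admissibility and the compactness of $\T^6$, its further image under $Dh_a$ is uniformly transverse to $E_0^{cs}$. The second application of $Df_0^N$ brings it back to within $o(1)$ of $E_0^u$. The total expansion is at least $C^{-1}e^{2r\Theta}$, with $C$ independent of $N$.

The same argument for the pair $E_0^{cu},E_0^s$ gives the lower bound $C^{-1}e^{-\Theta}$ on $\cC_\eta^{cu}$, and the argument for $\mathcal D^{-1}$ is symmetric. So (a) and (b) hold for large $N$ with $\varphi=\frac32\Theta$.

Backward orbits from $V$ converge uniformly to $c$, where all exponents on $E_0^{cu}$ are positive. Hence $\|Df_0^{-2N}|E_0^{cu}\|\to0$ uniformly over $V$. This gives (c) for $a=0$ and large $N$, and compactness then provides $\epsilon_2$.
\end{proof}

Let $\gamma=\max\varphi$, and choose $t>0$ with
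\begin{equation}\label{drift}
(1-t)\log2>t\gamma.
\end{equation}
By Proposition \ref{pert}, there is a balanced volume $\nu$ giving mass more than $1-t$ to the set of $(q,a)$ such that $|a|<\epsilon_2$ and $g_a(q)$ lies over the open $\eta$-ball about $c$. Apply Proposition \ref{volume} to $\nu$. Writing points of $M$ as $(b,p,a,\bar a)$, put
\[
U=\{|b-c|<\eta,\ |\bar a|<\epsilon_2\},\qquad W=\{b\in V,\ |\bar a|\le2\epsilon_2\}.
\]
Then $\vol(U)=\vol(f_k^{-1}U)>1-t$.

\begin{lem}\label{open}
For large $k$, every $f$ in some $C^1$-neighbourhood of $f_k$ satisfies:
\begin{enumerate}
\item[(a)] $f$ is $r$-pinched with $n=1$ and the function $\varphi$, and $\dim E^c=2$;
\item[(b)] the unit vectors of $E^c$ project into the interior of $\cC^c_\eta$, and their components along $\T^6\times\T^6$ have length less than $\min\{1/2,\epsilon_2/\delta\}$;
\item[(c)] $\|Df^{-1}|E^c\|<1/2$ on $W$;
\item[(d)] $E^s$ is complementary to the constant distribution $E_0^{cu}\oplus T\T^6\oplus0$.
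\end{enumerate}
\end{lem}

\begin{proof}
All four conditions are $C^1$-open, so it is enough to treat $f_k$. Identify $G^0$ with $TQ$ by projection. This changes norms by a factor $1+o(1)$ and turns $Df_k|G^0$ into $D_qg_a+o(1)$, uniformly as $k\to\infty$. Thus $Df_k|G^0$ satisfies the conclusions of Lemma \ref{cones}, with a margin independent of large $k$.

The four invariant cone fields give an invariant splitting $G^0=G^s\oplus E^c\oplus G^u$, whose terms project into the interiors of $\cC_\eta^s$, $\cC_\eta^c$ and $\cC_\eta^u$. Set $E^s=G^s\oplus G^-$ and $E^u=G^u\oplus G^+$. The bundles $G^0,G^+,G^-$ become orthogonal, and the rates on $G^\pm$ become arbitrarily strong, as $k\to\infty$. So (a) follows from Lemma \ref{cones}(b). Statement (c) follows from Lemma \ref{cones}(c), and (b) and (d) from the convergence of the splitting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
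Stable ergodicity is $C^1$-dense among volume preserving partially hyperbolic $C^2$ diffeomorphisms \cite[Theorem A]{ACW}. Hence the neighbourhood in Lemma \ref{open} contains a non-empty $C^1$-open set $\mathcal U$ of $\vol$-preserving $C^2$ diffeomorphisms, all of them ergodic. It contains $C^\infty$ maps, since these are $C^1$-dense among volume preserving diffeomorphisms \cite{Avi}.

Let $f\in\mathcal U$. By Lemma \ref{open}(b), a complete surface whose tangent planes are close enough to $E^c$ projects to a complete $\eta$-surface in $Q$. None exists by Proposition \ref{nonint}. Together with Lemmas \ref{cs} and \ref{open}(d), this proves (i).

For $\mathbf x\in M$, let $R(\mathbf x)$ be the supremum of the radii at $\mathbf x$ of the integral surfaces of $E^c$ through $\mathbf x$. Set $R(\mathbf x)=0$ if there are none. Projection to $Q$ shortens center curves by a factor less than $2$, so our choice of $\eta$ gives
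\begin{equation}\label{bounded}
R\le\delta/2\quad\text{on }U.
\end{equation}
By Lemma \ref{open}(a), we have $R(f\mathbf x)\ge e^{-\gamma}R(\mathbf x)$ for every $\mathbf x$.

Suppose that $f\mathbf x\in U$. By Lemma \ref{open}(b), a center curve of length less than $\delta$ starting at $f\mathbf x$ stays in $W$. By Lemma \ref{open}(c), its preimage is at most half as long. Therefore $R(f\mathbf x)\ge\min\{2R(\mathbf x),\delta\}$, and \eqref{bounded} gives
\[
R(f\mathbf x)\ge2R(\mathbf x)\quad\text{whenever }f\mathbf x\in U.
\]
By ergodicity, the orbit of almost every $\mathbf x$ visits $U$ with frequency greater than $1-t$. If $R(\mathbf x)>0$ for such a point, then $R(f^n\mathbf x)\to\infty$ by \eqref{drift}, contradicting \eqref{bounded}. So $\{R>0\}$ has zero volume.

By Lemma \ref{limit}, the closure of each set $\{R\ge1/j\}$ is contained in $\{R>0\}$, and hence has empty interior. Thus $\{R>0\}$ is meagre. By Lemma \ref{cs} it contains every integral manifold of $E^{cs}$, which proves (ii). Finally, a smooth conjugacy \cite{Mos} turns $\vol$ into Lebesgue measure on $\T^{17}$.
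\end{proof}

\section{Corank one and slow growth}\label{sec:app}

\subsection{Dimension four}

\begin{proof}[Proof of Theorem \ref{four}]
Take $f_0$ from Proposition \ref{model} with $d=2$. There are $\delta>0$ and $\vartheta<1$ such that $\|Df^{-1}|E^c\|\le\vartheta$ on the $2\delta$-ball about $P$, for all $f$ near $f_0$. Choose $\eta<\delta$ as in Proposition \ref{nonint}, applied with $\delta/2$.

If $f$ is close enough to $f_0$, then $E^c$ lies in the interior of $\cC^c_\eta$ and $E^s$ is complementary to $E_0^{cu}$. So (i) follows from Proposition \ref{nonint} and Lemma \ref{cs}.

The hyperbolic fixed point $P$ continues to a fixed point $P_f$ within distance $\eta$ of $P$. Define $R$ as in Section \ref{sec:rec}. Then $R(P_f)\le\delta/2$ and $R(P_f)\ge\min\{R(P_f)/\vartheta,\delta\}$, so $R(P_f)=0$. Thus $P_f$ lies on no integral manifold of $E^c$ and, by Lemma \ref{cs}, on none of $E^{cs}$.
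\end{proof}

\subsection{Suspensions}

\begin{proof}[Proof of Theorem \ref{slow}]
Take $r>1/\chi$ and a smooth $f\in\mathcal U$ as in Section \ref{sec:rec}. It is $r$-pinched with $n=1$, and we may take $\varphi$ smooth since the inequalities are strict. Put $\tau=r\varphi$ and
\[
\widehat M=(M\times\R)\big/\big((\mathbf x,t)\sim(f\mathbf x,t-\tau(\mathbf x))\big),\qquad g(\mathbf x,t)=(\mathbf x,t+1).
\]
The map $g$ preserves $\vol\times dt$ and the bundles $\widehat E^c=E^c\oplus\R\partial_t$,
\begin{align*}
\widehat E^s&=\Big\{\Big(X,\ \sum_{i\ge0}d\tau(Df^iX)\Big):X\in E^s\Big\},\\
\widehat E^u&=\Big\{\Big(X,\ -\sum_{i\ge1}d\tau(Df^{-i}X)\Big):X\in E^u\Big\}.
\end{align*}

On the fundamental domain $0\le t<\tau(\mathbf x)$ we have
\[
g^n(\mathbf x,t)=(f^j\mathbf x,\ t+n-\tau_j(\mathbf x)),\qquad \tau_j=\sum_{0\le i<j}\tau\circ f^i,
\]
where $|\tau_j(\mathbf x)-n|\le\max\tau$ and $j=O(n)$. By pinching, $\|Df^j|E^s\|\le e^{-\tau_j}\le Ce^{-n}$, and $\|Df^i|E^c\|\le e^{\tau_i/r}\le Ce^{n/r}$ for $i\le j$. Hence
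\[
\|Dg^n|\widehat E^s\|\le Ce^{-n},\qquad \|Dg^n|\widehat E^c\|\le C(1+n)e^{n/r}\le C'e^{\chi n}.
\]
The estimates for $g^{-n}$ are symmetric.

An integral manifold of $\widehat E^c$, or of $\widehat E^{cs}=E^{cs}\oplus\R\partial_t$, lifts to $M\times\R$. The lift meets the slices $M\times\{t\}$ transversally, in integral manifolds of $E^c$ or $E^{cs}$. These are complete if the original manifold is. So (i) and (ii) for $f$ imply (i) and (ii) for $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avi} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010), 5--18.

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496.

\bibitem{BC} P. Berger and P. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. 329 (2014), 239--262.

\bibitem{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence}, Geom. Topol. 24 (2020), 1751--1790.

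\bibitem{BBI} M. Brin, D. Burago and S. Ivanov, \emph{On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group}, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004, 307--312.

\bibitem{BW08} K. Burns and A. Wilkinson, \emph{Dynamical coherence and center bunching}, Discrete Contin. Dyn. Syst. 22 (2008), 89--100.

\bibitem{BW10} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010), 451--489.

\bibitem{Ham14} A. Hammerlindl, \emph{Center bunching without dynamical coherence}, arXiv:1410.8629.

\bibitem{Ham16} A. Hammerlindl, \emph{Constructing center-stable tori}, arXiv:1610.06290.

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{LTW16} S. Luzzatto, S. T\"ureli and K. War, \emph{A Frobenius theorem for corank-1 continuous distributions in dimensions two and three}, arXiv:1411.5896.

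\bibitem{LTW19} S. Luzzatto, S. T\"ureli and K. War, \emph{Integrability of continuous bundles}, J. Reine Angew. Math. 752 (2019), 229--264.

\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Par} K. Parwani, \emph{On 3-manifolds that support partially hyperbolic diffeomorphisms}, arXiv:1001.1029.

\bibitem{HHUs} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A survey on partially hyperbolic dynamics}, arXiv:math/0609362.

\bibitem{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A non-dynamically coherent example on $\T^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1023--1032.

\bibitem{SS} R. Sturman and J. Stark, \emph{Semi-uniform ergodic theorems and applications to forced systems}, Nonlinearity 13 (2000), 113--143.

\bibitem{Tur} S. T\"ureli, \emph{The ball-box theorem for a class of non-differentiable tangent subbundles}, arXiv:1606.00628.

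\bibitem{Wil} A. Wilkinson, \emph{Stable ergodicity of the time-one map of a geodesic flow}, Ergodic Theory Dynam. Systems 18 (1998), 1545--1587.

\end{thebibliography}

\end{document}
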